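\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\whg}{\widehat{\gamma}_s}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\epr}{\hfill$\blacksquare$\par\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\title{On Verifiable Conditions for $\ell_1$-Recovery\\ at Nearly Optimal Sparsity Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study polynomial-time tests which certify that a $k\times n$ sensing matrix is $s$-good, that is, that $\ell_1$ minimization recovers every $s$-sparse signal from noiseless observations. When $n\ge 32k$, the linear programming test of Juditsky and Nemirovski can succeed only for $s<2\sqrt{2k}$, and they asked whether verifiability can be had at a lower price. We give a linear program which applies to every matrix, is never weaker than theirs, and is larger only by a polylogarithmic factor. Our principal result is that for all $s\le n$ this program certifies $s$-goodness of a matrix with $O(s\ln^{4+\delta}(en/s))$ rows, built in deterministic polynomial time; here $\delta>0$ is arbitrary. No $s$-good matrix with $s\ge2$ has fewer than order $s\ln(en/s)$ rows. We also obtain Euclidean error bounds for noisy recovery, and explicit subspaces of $\ell_1^n$ of proportional dimension and polylogarithmic distortion.
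\end{abstract}

\section{Introduction}\label{sec:intro}
A basic problem of Compressed Sensing is to estimate a nearly sparse signal $w\in\bbr^n$ from
\[
y=Aw+\xi,\qquad \|\xi\|\le\varepsilon,
\]
where $A$ is a $k\times n$ matrix with columns $A_1,\dots,A_n$ and $\|\cdot\|$ is a norm on $\bbr^k$ with conjugate $\|\cdot\|_*$. The standard estimate is the {\sl $\ell_1$-recovery}
\begin{equation}\label{L1}
\widehat w\in\mathop{\rm Argmin}_z\{\|z\|_1:\ \|Az-y\|\le\varepsilon\}.
\end{equation}
We use the terminology of Juditsky and Nemirovski \cite{JN}. The matrix $A$ is {\sl $s$-good} if for $\varepsilon=0$ every $w$ with at most $s$ nonzero entries is the only solution of (\ref{L1}). Let $\|x\|_{s,1}$ be the sum of the $s$ largest magnitudes of entries of $x$, and let $\whg(A,\beta)$ be the least $\gamma\ge0$ such that
\begin{equation}\label{gam}
\|x\|_{s,1}\le\beta\|Ax\|+\gamma\|x\|_1\qquad\mbox{for all }x\in\bbr^n.
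\end{equation}
For $\beta=\infty$ the inequality is required only on $\Ker A$, and $\beta$ is dropped from the notation. By \cite[Theorems 1--3]{JN}, $A$ is $s$-good if and only if $\whg(A)<1/2$, and (\ref{gam}) with $\gamma<1/2$ and $\beta<\infty$ implies
\begin{equation}\label{err}
\|\widehat w-w\|_1\le(1-2\gamma)^{-1}\left[4\beta\varepsilon+2\|w-w^s\|_1\right],
\end{equation}
where $w^s$ is a best $s$-sparse approximation of $w$.

A Gaussian matrix with $k$ of order $s\ln(en/s)$ is $s$-good with high probability \cite{CT}, and for $s\ge2$ this order is necessary \cite{FPRU}. However, computing $\whg(A)$ is NP-hard \cite{TP}, so we cannot simply check the matrix we have drawn. The main result of \cite{JN} is the efficiently computable bound $\whg(A,s\beta)\le\alpha_s(A,\beta)$, where
\begin{equation}\label{alpha}
\alpha_s(A,\beta)=\min_{Y=[y_1,\dots,y_n]}\Big\{\max_{i}\|(I-Y^TA)e_i\|_{s,1}:\ \|y_1\|_*,\dots,\|y_n\|_*\le\beta\Big\}.
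\end{equation}
The same paper proves that for $n\ge32k$ the condition $\alpha_s(A)<1/2$ forces $s<2\sqrt{2k}$, {\sl whatever the matrix}, and leaves open whether another verifiable condition can do better. Further bounds on $\whg$ were proposed in \cite{dAEG,CMX}; we know of no guarantee beyond the order $\sqrt k$ for their polynomial-time versions.

An alternative to testing is to build a matrix which is $s$-good by construction. Explicit matrices with the Restricted Isometry property first passed the square root in \cite{BDFKK}, and have recently reached $s=k^{2/3-o(1)}$ \cite{KM}. For $s$-goodness alone, expander graphs do better. Constant-degree expanders handle the case where $s$ and $k$ are fixed fractions of $n$ \cite{CRVW,BN}. For general $s$ and $n$, the best results known to us come from lossless expanders \cite{BGIKS,GUV} and give
\begin{equation}\label{old}
k\le s^{1+a}(\ln n)^{O(1+1/a)}\quad(a>0)\qquad\mbox{or}\qquad k\le s\exp\{O((\ln\ln n)^2)\}.
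\end{equation}
When $s$ is, say, a fractional power of $n$, both bounds exceed $s$ by more than any power of $\ln n$.

Our aim is to show that verifiability and explicitness together cost only a polylogarithmic factor. Throughout, $\delta\in(0,1)$ is arbitrary but fixed, and $O(1)$ denotes positive constants depending only on $\delta$. {\sl Explicit} means computable deterministically in polynomial time. We prove the following.
\begin{enumerate}
\item In Section \ref{sec:lift} we define a quantity $\alpha^\star_s(A,\beta)$ such that for every matrix
\[
\whg(A,s\beta)\le\alpha_s^\star(A,\beta)\le\alpha_s(A,\beta).
\]
For $k\le n$, $\alpha_s^\star(A)$ is the value of an explicit linear program with at most $O(1)n^2\ln^{3+\delta}(2n)$ variables and constraints. The program for $\alpha_s(A)$ has order $n^2$ of them.
\item In Section \ref{sec:perf} we prove the main theorem: for all $s\le n$ there is an explicit matrix with entries $0,\pm1$ and
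\[
k\le O(1)\,s\ln^{4+\delta}(en/s)
\]
rows for which $\alpha_s^\star(A)\le1/4$. Thus the new test comes within the factor $O(1)\ln^{3+\delta}(en/s)$ of the least possible number of rows, and the overhead in (\ref{old}) becomes polylogarithmic. We also show that the gain requires structure in $A$: it does not occur for Gaussian matrices.
\item In Section \ref{sec:l2}, at the cost of two more logarithms, we obtain explicit matrices with Euclidean error bounds of the kind usually derived from Restricted Isometry. Their kernels give subspaces of $\ell_1^n$ of proportional dimension with distortion $O(\ln^{3+\delta}n)$. The best earlier explicit bound known to us is $(\ln n)^{O(\ln\ln\ln n)}$, due to Guruswami, Lee and Razborov \cite{GLR}.
\end{enumerate}

Several ingredients are borrowed. Improving a linear decision rule by lifting the underlying polytope is a known device of robust optimization \cite{CZ}. Matrices made of incoherent blocks placed along a pseudorandom set system appear in \cite{Ind07,GLR}; in \cite{GLR} the losses at successive scales multiply, whereas in our $\ell_1$ analysis they add. Our set systems are dispersers, built by the scheme of Ta-Shma, Umans and Zuckerman \cite{TUZ}. Dispersers and extractors have been used to isolate the elements of a sparse support in \cite{Ind02,Ind08}, and recently in \cite[Appendix C]{BZ}, where sparse $0/1$ vectors are decoded by peeling. These last three works concern sets or exactly sparse vectors, and not $\ell_1$ minimization. What we add is that the weak expansion of a disperser already suffices for (\ref{gam}), and that the resulting proof can be found by linear programming.

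We write $[n]=\{1,\dots,n\}$, $\log=\log_2$, and $x_B$ for the restriction of $x$ to $B\subset[n]$.

\section{Lifted bounds on $\whg(\cdot)$}\label{sec:lift}
\subsection{Characteristic $\alpha_\cL(\cdot)$: definition and basic properties}
In (\ref{alpha}), the entry $x_i$ is estimated by one linear form $y_i^TAx$, regardless of where the other large entries of $x$ lie. We shall keep several forms for each entry and choose among them once the support is known.

\begin{definition}\label{def:lift}
Let $E$ be a finite set, let $\pi:E\to[n]$, and put $(\Pi u)_i=\sum_{e:\pi(e)=i}u_e$ for $u\in\bbr^E$. Let $Q\subset\bbr^E_+$ be a polytope. We call $\cL=(E,\pi,Q)$ an {\rm $s$-lifting} if
\par{\rm (a)} $\|\Pi u\|_\infty\le1$ and $\|\Pi u\|_1\le s$ for all $u\in Q$;
\par{\rm (b)} the indicator of every set $I\subset[n]$ with $|I|\le s$ belongs to $\Pi Q$.
\par\noindent Given vectors $y_e\in\bbr^k$, $e\in E$, put $R_{ei}=\mathbf 1\{\pi(e)=i\}-y_e^TA_i$. We set
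\begin{equation}\label{alphaL}
\alpha_\cL(A,\beta)=\min_{\{y_e\}}\Big\{\max_{i\in[n]}\,\max_{u\in Q}\sum_{e\in E}u_e|R_{ei}|:\ \|y_e\|_*\le\beta,\ e\in E\Big\}.
\end{equation}
\end{definition}

Two properties follow directly from the definition.

\noindent{\bf A.} The quantity $\alpha_\cL(A)=\alpha_\cL(A,\infty)$ depends only on the row space of $A$, and does not grow when rows are added.

\noindent{\bf B.} Let $Q=\{u\ge0:\ \exists\theta\ge0,\ Fu+G\theta\le f\}$. By linear programming duality, $\alpha_\cL(A,\beta)$ is the least $\alpha$ for which there exist $y_e$ with $\|y_e\|_*\le\beta$ and vectors $\zeta_1,\dots,\zeta_n\ge0$ such that
\begin{equation}\label{LP}
f^T\zeta_i\le\alpha,\qquad G^T\zeta_i\ge0,\qquad (F^T\zeta_i)_e\ge\pm R_{ei}\qquad(i\in[n],\ e\in E).
\end{equation}
This is a convex program, and for $\beta=\infty$ a linear one.

\begin{theorem}\label{th:valid}
For every $s$-lifting $\cL$, every $A$ and every $\beta\in[0,\infty]$,
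\[
\whg(A,s\beta)\le\alpha_\cL(A,\beta)\le\alpha_s(A,\beta).
\]
In particular, $\alpha_\cL(A)<1/2$ implies that $A$ is $s$-good.
\end{theorem}
{\bf Proof.} Let $\{y_e\}$ be optimal in (\ref{alphaL}). Given $x$, let $I$ index its $s$ entries of largest magnitude, and use (b) to choose $u\in Q$ such that $\Pi u$ is the indicator of $I$. Since $x_{\pi(e)}=y_e^TAx+\sum_iR_{ei}x_i$ and $\sum_eu_e=s$,
\[
\|x\|_{s,1}=\sum_eu_e|x_{\pi(e)}|\le\sum_eu_e|y_e^TAx|+\sum_i|x_i|\sum_eu_e|R_{ei}|\le s\beta\|Ax\|+\alpha_\cL(A,\beta)\|x\|_1 .
\]
(For $\beta=\infty$ we take $x\in\Ker A$, and the first term is absent.) This is the first inequality. For the second, let $Y$ be optimal in (\ref{alpha}) and take the $\pi(e)$-th column of $Y$ as $y_e$. With $D=I-Y^TA$, property (a) gives
\[
\sum_eu_e|R_{ei}|=\sum_{i'}(\Pi u)_{i'}|D_{i'i}|\le\|De_i\|_{s,1}\le\alpha_s(A,\beta)
\]
for all $u\in Q$ and $i\in[n]$. \epr

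\subsection{The lifting generated by partitions}
From now on
\[
\ell=\lceil\log n\rceil,\qquad \lambda_j=\ell-j+2\quad(0\le j\le\ell).
\]
We need a short list of partitions of $[n]$ such that every large set is scattered by one of them.

\begin{proposition}\label{prop:part}
There is an absolute integer constant $C\ge8$ such that for every $n$ one has explicit nonempty families $\cH_0,\dots,\cH_\ell$ of partitions of $[n]$ with the following properties.
\par{\rm (i)} $|\cH_j|\le O(1)\lambda_j^{2+\delta}$, and $\cH_0$ consists of the partition with one cell.
\par{\rm (ii)} Each partition in $\cH_j$ has at most $2^{j+1}$ cells, each of cardinality at most $2^{\ell-j}$.
\par{\rm (iii)} Every $S\subset[n]$ with $|S|\ge\tau_j:=C\lambda_j2^j$ meets at least $2^j/C$ cells of some partition in $\cH_j$.
\end{proposition}
We prove Proposition \ref{prop:part} in Appendix \ref{app}. Note that (iii) separates only a fraction of order $1/\lambda_j$ of a set of size $\tau_j$, and only in one partition. This is much less than lossless expansion.

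Given $1\le s\le n$, let $J$ be the least $j\ge0$ with $2\tau_j\ge s$; since $\tau_\ell\ge n$, we have $J\le\ell$. Put
\[
N_j=2C^2\lambda_j,\qquad E=\{(j,h,i):\ 0\le j\le J,\ h\in\cH_j,\ i\in[n]\},\qquad\pi(j,h,i)=i.
\]
Let $Q$ consist of those $u\in\bbr^E_+$ which satisfy the inequalities in Definition \ref{def:lift}(a) and for which there exist $\theta_{jh}\ge0$ with
\begin{equation}\label{Q}
\sum_{i\in B}u_{jhi}\le\theta_{jh}\quad\mbox{for every cell $B$ of $h\in\cH_j$},\qquad\sum_{h\in\cH_j}\theta_{jh}\le N_j\qquad(0\le j\le J).
\end{equation}

\begin{lemma}\label{lem:peel}
The triple $\cL_s=(E,\pi,Q)$ is an $s$-lifting.
\end{lemma}
{\bf Proof.} Only (b) needs proof. Given $I$ with $|I|\le s$, we start from $S=I$ and remove elements in stages $j=J,J-1,\dots,0$. Stage $j$ will begin with $|S|\le2\tau_j$; for $j=J$ this holds by the choice of $J$.

Let $j\ge1$. As long as $|S|\ge\tau_j$, take a partition $h\in\cH_j$ given by (iii) and remove one element of $S$ from each cell which $S$ meets. Such a step removes at least $2^j/C$ elements, so there are at most $2\tau_jC2^{-j}=N_j$ steps. At the end $|S|<\tau_j\le2\tau_{j-1}$, as required. At stage $0$ we use the one-cell partition and remove the remaining elements one at a time, in at most $2\tau_0\le N_0$ steps.

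Let $\theta_{jh}$ be the number of steps of stage $j$ which used $h$. Put $u_{jhi}=1$ if $i$ was removed in one of them, and $u_{jhi}=0$ otherwise. A step takes at most one element from a cell, so (\ref{Q}) holds, and $\Pi u$ is the indicator of $I$. \epr

We define
\[
\alpha_s^\star(A,\beta)=\alpha_{\cL_s}(A,\beta).
\]
The lifting depends only on $n$ and $s$. By (i), $|E|\le O(1)n\ln^{3+\delta}(2n)$, and $Q$ is described by $O(1)|E|$ variables and inequalities. Hence (\ref{LP}) has the size stated in the Introduction, and $\alpha_s^\star(A)<1/2$ is a sufficient condition for $s$-goodness which can be checked in polynomial time for any rational matrix.

\section{Performance of the lifted condition}\label{sec:perf}
\subsection{Matrices with incoherent blocks}
Let $h$ be a partition of $[n]$. We call a matrix with $n$ columns {\sl $(h,\mu)$-incoherent} if its columns have unit Euclidean norm, columns from different cells have disjoint supports, and distinct columns from the same cell have inner product of magnitude at most $\mu$.

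\begin{proposition}\label{prop:block}
Suppose that for every $j\le J$ and $h\in\cH_j$ the row space of $A$ contains the rows of an $(h,\mu_j)$-incoherent matrix $A^{jh}$. Then
\[
\alpha_s^\star(A)\le\sum_{j=0}^JN_j\mu_j .
\]
\end{proposition}
{\bf Proof.} For $e=(j,h,i')$ choose $y_e$ so that $y_e^TA$ is row $i'$ of the Gram matrix $(A^{jh})^TA^{jh}$. Fix a column $i$, and let $B_h$ be the cell of $h$ containing $i$. Then $R_{ei}=0$ if $i'=i$ or $i'\notin B_h$, and $|R_{ei}|\le\mu_j$ otherwise. By (\ref{Q}), every $u\in Q$ satisfies
\[
\sum_eu_e|R_{ei}|\le\sum_j\mu_j\sum_{h\in\cH_j}\sum_{i'\in B_h}u_{jhi'}\le\sum_j\mu_j\sum_{h\in\cH_j}\theta_{jh}\le\sum_jN_j\mu_j .
\]
\epr

The usual mutual incoherence condition requires $\mu$ of order $1/s$, which is the source of the square root. In Proposition \ref{prop:block} the factor $s$ is replaced by the logarithmic factors $N_j$. The blocks are supplied by the following standard derandomization.

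\begin{lemma}\label{lem:inc}
Let $\mu\in(0,1]$ be rational, and let $p,m$ be positive integers with $m\ge4\mu^{-2}\ln(2p)$. There are explicit $v_1,\dots,v_p\in\{-1,1\}^m$ with $|v_a^Tv_b|\le\mu m$ for $a\ne b$.
\end{lemma}
{\bf Proof.} Put $\rho=1+\mu$, so that $\mu/2\le\ln\rho\le\mu$. Given $v_1,\dots,v_{b-1}$, consider
\[
\Psi(v)=\sum_{a<b}\big(\rho^{v_a^Tv}+\rho^{-v_a^Tv}\big).
\]
Its mean over $\{-1,1\}^m$ is at most $2p\cosh^m(\ln\rho)\le2p\exp\{m\ln^2\rho/2\}$. When some coordinates of $v$ are fixed, the conditional mean of each term is a product of $m$ known rational numbers. We can therefore fix the coordinates one by one without increasing the conditional mean of $\Psi$. The resulting vector $v_b$ satisfies, for all $a<b$,
\[
|v_a^Tv_b|\le{\ln(2p)\over\ln\rho}+{m\ln\rho\over2}\le{2\ln(2p)\over\mu}+{m\mu\over2}\le\mu m.
\]
\epr

Let $h\in\cH_j$. Give each cell its own $m=\lceil4\lambda_j\mu^{-2}\rceil$ rows, and place the vectors $v_a/\sqrt m$ in them. By Proposition \ref{prop:part}(ii) this yields
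\begin{equation}\label{rows}
\mbox{an explicit $(h,\mu)$-incoherent matrix with at most } 10\cdot2^j\lambda_j\mu^{-2}\mbox{ rows}.
\end{equation}

\subsection{Nearly linear bound}
\begin{theorem}\label{th:main}
Given $1\le s\le n$ and $\gamma\in(0,1/2)$, one can construct, deterministically and in time polynomial in $n$ and $1/\gamma$, a $k\times n$ matrix $A$ with entries $0,\pm1$ such that
\[
k\le O(1)\,\gamma^{-2}s\ln^{4+\delta}(en/s)\qquad\mbox{and}\qquad\whg(A)\le\alpha_s^\star(A)\le\gamma .
\]
\end{theorem}
{\bf Proof.} We may assume that $1/\gamma$ is an integer. Put
\[
\mu_j={\gamma\over4N_j}\Big({3\over4}\Big)^{J-j},\qquad0\le j\le J.
\]
Stack the $(h,\mu_j)$-incoherent matrices (\ref{rows}) for all $j\le J$ and $h\in\cH_j$, and rescale the rows to have entries $0,\pm1$. Since $\sum_jN_j\mu_j\le\gamma$, Proposition \ref{prop:block} and Theorem \ref{th:valid} give $\whg(A)\le\alpha_s^\star(A)\le\gamma$.

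Let us count the rows. By (\ref{rows}), Proposition \ref{prop:part}(i) and the inequality $\lambda_j\le(1+J-j)\lambda_J$,
\[
k\le O(1)\gamma^{-2}2^J\sum_{j=0}^J\Big({8\over9}\Big)^{J-j}\lambda_j^{5+\delta}\le O(1)\gamma^{-2}2^J\lambda_J^{5+\delta}.
\]
If $J\ge1$, minimality of $J$ gives $C\lambda_J2^J=\tau_J\le2\tau_{J-1}<s$. If $J=0$, there is just one partition, and $k\le O(1)\gamma^{-2}\lambda_0^3$. In both cases $k\le O(1)\gamma^{-2}s\lambda_J^{4+\delta}$. Finally, $2\tau_J\ge s$ and $2^\ell\le2n$ imply
\[
2^{\lambda_J}\le8n2^{-J}\le16C\lambda_J\,n/s,
\]
whence $\lambda_J\le O(1)\ln(en/s)$. \epr

\subsection{Limits of performance}
The row spaces of the above matrices contain vectors with small supports. Some localization of this kind is necessary, whichever lifting is used.

\begin{proposition}\label{prop:limit}
Suppose that $\|A^Ty\|_\infty\le\Theta n^{-1}\|A^Ty\|_1$ for all $y\in\bbr^k$. If $\alpha_\cL(A)<1/2$ for some $s$-lifting $\cL$, $1\le s\le n$, then $s<3\Theta$.
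\end{proposition}
{\bf Proof.} Let $\{y_e\}$ be optimal in (\ref{alphaL}), and let $u\in Q$ be such that $\Pi u$ is the indicator of an $s$-element set $I$. For each $i\in I$ we have $\sum_{e:\pi(e)=i}u_e|1-y_e^TA_i|<1/2$. Hence $\sum_eu_e\|A^Ty_e\|_\infty>s/2$. Summing over all columns,
\[
{n\over2}>\sum_eu_e\sum_i|R_{ei}|\ge\sum_eu_e\big(\|A^Ty_e\|_1-1\big)>{ns\over2\Theta}-s.
\]
Since $s\le n$, the claim follows. \epr

\paragraph{Discussion.} Let $A$ be standard Gaussian, with $k$ and $n/k$ large and $\ln n\le k$. With high probability its columns have norms $O(\sqrt k)$ and $\|A^Ty\|_1$ is at least of order $n\|y\|_2$ for all $y$ \cite{FLM}. Then $\Theta=O(\sqrt k)$, and no lifting passes the square root. This agrees with the evidence that Restricted Isometry of such matrices is hard to certify beyond that level \cite{DKWB}. The difference between the two tests is that $\alpha_s$ is confined to the square root on all matrices with $n\ge32k$, while $\alpha_s^\star$ is nearly optimal on matrices which we can write down. We do not know whether the exponent $4+\delta$ can be lowered to the optimal value $1$. Our constants are large, and Theorem \ref{th:main} should be read as an asymptotic statement.

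\section{Euclidean error bounds for imperfect $\ell_1$-recovery}\label{sec:l2}
Theorem \ref{th:main} spends few rows on the low levels $j$. If all levels receive comparable budgets, the same construction controls the Euclidean norm. In this section $\|\cdot\|=\|\cdot\|_2$.

\begin{theorem}\label{th:l2}
For all $1\le s\le n$ there is an explicit $k\times n$ matrix $A$ with columns of unit Euclidean norm and $k\le O(1)s\ln^{6+\delta}(2n)$, such that $\alpha_s^\star(A)\le1/4$ and
\begin{equation}\label{l2}
\|x\|_2\le\Lambda\|Ax\|_2+{\|x\|_1\over4\sqrt s}\quad\mbox{for all }x\in\bbr^n,\qquad\mbox{where }\Lambda\le O(1)\ln^{2+\delta}(2n).
\end{equation}
Consequently, for every $w\in\bbr^n$ the recovery {\rm(\ref{L1})} satisfies
\[
\|\widehat w-w\|_1\le8\Lambda\sqrt s\,\varepsilon+4\|w-w^s\|_1,\qquad
\|\widehat w-w\|_2\le4\Lambda\varepsilon+s^{-1/2}\|w-w^s\|_1 .
\]
\end{theorem}
{\bf Proof.} $1^0$. Put
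\[
\lambda=\lambda_0,\quad L=C\lambda\ge16,\quad J'=\lceil\log s\rceil,\quad\sigma=2048\,C^4\lambda^2s,\quad\mu_j=\big\lceil\sqrt{\sigma2^{-j}}\,\big\rceil^{-1}.
\]
Then $J\le J'\le\ell$, and $2^j/(4\sigma)\le\mu_j^2\le2^j/\sigma$ for $j\le J'$. For $j\le J'$ and $h\in\cH_j$, let $A^{jh}$ be the $(h,\mu_j)$-incoherent matrix (\ref{rows}). There are $H\le O(1)\lambda^{3+\delta}$ of these, each with at most $40\lambda\sigma$ rows. Let $A$ be their stack divided by $\sqrt H$. It has unit columns and at most $O(1)s\lambda^{6+\delta}$ rows. Since $2^{J'}\le2s$, Proposition \ref{prop:block} gives
\[
\alpha_s^\star(A)\le2C^2\lambda\sum_{j\le J'}\sqrt{2^j/\sigma}\le8C^2\lambda\sqrt{2s/\sigma}=1/4.
\]

$2^0$. Let $B$ be a cell of $h\in\cH_j$, and let $\Phi_B$ consist of the columns of $A^{jh}$ indexed by $B$. Taking inner products of $\Phi_Bx_B$ with these columns, we get $\|x_B\|_\infty\le\|\Phi_Bx_B\|_2+\mu_j\|x_B\|_1$. The vectors $\Phi_Bx_B$ have disjoint supports, and there are at most $2^{j+1}$ of them. Therefore
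\begin{equation}\label{cells}
\sum_{B\in h}\|x_B\|_\infty\le\sqrt{2^{j+1}}\,\|A^{jh}x\|_2+\sqrt{2^j/\sigma}\,\|x\|_1 .
\end{equation}
Let $x_1^*\ge x_2^*\ge\dots$ be the magnitudes of the entries of $x$, continued by zeros. Put $a_0=x_1^*$ and $a_j=x^*_{L2^j}$ for $1\le j\le J'$. For each $j\le J'$ there is $h_j\in\cH_j$ for which the left-hand side of (\ref{cells}) is at least $2^ja_j/C$. This is clear if $j=0$ or $L2^j>n$; otherwise apply Proposition \ref{prop:part}(iii) to the positions of the $L2^j\ge\tau_j$ largest magnitudes. Squaring, we obtain
\[
2^ja_j^2\le C^2\big(4\|A^{jh_j}x\|_2^2+2\|x\|_1^2/\sigma\big).
\]
Now split the ranks into the ranges $[1,2L]$, $(L2^j,L2^{j+1}]$ for $1\le j\le J'$, and the rest. In the last range $x_i^*\le\|x\|_1/(2Ls)$. Since $J'+1\le\lambda$,
\[
\|x\|_2^2\le2L\sum_{j=0}^{J'}2^ja_j^2+{\|x\|_1^2\over2Ls}
\le8LC^2H\|Ax\|_2^2+\Big({4LC^2\lambda\over\sigma}+{1\over2Ls}\Big)\|x\|_1^2 .
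\]
Each of the two fractions in parentheses is at most $1/(32s)$. This proves (\ref{l2}) with $\Lambda^2=8LC^2H\le O(1)\lambda^{4+\delta}$.

$3^0$. As $\|x\|_{s,1}\le\sqrt s\|x\|_2$, inequality (\ref{gam}) holds with $\beta=\Lambda\sqrt s$ and $\gamma=1/4$, and (\ref{err}) gives the first error bound. The second follows from the first by applying (\ref{l2}) to $x=\widehat w-w$, for which $\|Ax\|_2\le2\varepsilon$. \epr

\begin{corollary}\label{cor}
For all $1\le k\le n$ there is an explicit subspace $X\subset\bbr^n$ of codimension at most $k$ such that
\[
\|x\|_2\le O(1)\,{\ln^{3+\delta}(2n)\over\sqrt k}\,\|x\|_1\qquad\mbox{for all }x\in X.
\]
In particular, for fixed $\eta\in(0,1)$ there is an explicit $X$ with $\dim X\ge(1-\eta)n$ whose distortion $\max_{0\ne x\in X}\sqrt n\|x\|_2/\|x\|_1$ is $O(\ln^{3+\delta}n)$.
\end{corollary}
{\bf Proof.} Take the largest $s\le n$ for which the bound on the number of rows in Theorem \ref{th:l2} is at most $k$, and let $X=\Ker A$. If there is no such $s\ge1$, then $k\le O(1)\ln^{6+\delta}(2n)$ and $X=\bbr^n$ will do. \epr

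The optimal factor in Corollary \ref{cor}, attained by random subspaces, is of order $\min\{1,\sqrt{\ln(en/k)/k}\}$ for $k<n$ \cite{Kashin,GG}. Note that (\ref{l2}) bounds $\|Ax\|_2$ only from below; we do not claim that our matrices have the Restricted Isometry property.

\appendix
\section{Proof of Proposition \ref{prop:part}}\label{app}
We follow the scheme of \cite{TUZ}: the end of a binary string selects the hash function which is applied to its beginning. We give the details because we need specific exponents, and bounds in terms of $\lambda_j$ rather than $\log n$. Below, $\bE$ is the average over a list, and distance between distributions means total variation distance.

\subsection{Three known constructions}
\noindent{\bf F1} (strong extractors with constant entropy loss \cite{RRV}). For every $\eta\in(0,1)$ there is a positive integer $a=a(\eta)$ with the following property. For all integers $a<\kappa\le b$ there are explicit maps
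\[
\Ext_y:\{0,1\}^b\to\{0,1\}^{\kappa-a},\qquad y\in\{0,1\}^d,\quad d\le a\log^3(2b),
\]
such that $(y,\Ext_y(X))$ is within $\eta$ of uniform whenever $y$ is uniform and $X$ is independent of $y$ and uniform on a set of at least $2^\kappa$ strings.

\smallskip\noindent{\bf F2} (\cite[Theorem 3.3]{GUV} with $h=2$). For positive integers $m,\rho$ and a power of two $q$, there are explicit maps $\Gamma_y:\mathbb F_q^m\to\mathbb F_q^\rho$, $y\in\mathbb F_q$, such that
\[
\sum_y|\Gamma_y(U)|\ge(q-(m-1)\rho)|U|\qquad\mbox{whenever }|U|\le2^\rho .
\]

\noindent{\bf F3} (the Margulis--Gabber--Galil expander, see \cite[Section 8]{HLW}). On a set whose cardinality is a square there are eight explicit permutations such that the average $W$ of their permutation matrices satisfies $\|Wp\|_2\le0.9\|p\|_2$ for all $p$ with zero sum of entries.

\subsection{Balancing a set}
Let $K\le|V|$. A {\sl $(K,M,\eta)$-balancer} on $V$ is a list of maps $f_y:V\to[K]$, whose length is a power of two, with the following property. For every $T\subset V$ with $|T|\le K$ there are subsets $T_y\subset T$ such that $f_y$ is at most $M$-to-one on $T_y$ and $\bE_y|T\setminus T_y|\le\eta K$. It suffices to check this for $|T|=K$. The definition implies
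\begin{equation}\label{image}
|f_y(U)|\ge M^{-1}\big(|U|-|T\setminus T_y|\big)\qquad\mbox{for all }U\subset T.
\end{equation}

Suppose that $X$ is uniform on a $K$-element set $T$, the maps $f_y$ take values in a set of cardinality $K_0$ dividing $K$, and $(y,f_y(X))$ is within $\eta$ of uniform. By the definition of the distance,
\begin{equation}\label{excess}
\bE_y\sum_v\big(|T\cap f_y^{-1}(v)|-K/K_0\big)_+\le\eta K.
\end{equation}
So, after deleting on average at most $\eta K$ points, every fiber contains at most $K/K_0$ points of $T$. Hence for $b\ge1$ and $0\le\kappa\le b$, F1 gives
\begin{equation}\label{B0}
\mbox{an explicit $(2^\kappa,2^a,\eta)$-balancer on $\{0,1\}^b$ of length at most }2^{a\log^3(2b)}.
\end{equation}
(For $\kappa\le a$, use one constant map.) The next lemma makes the length depend only on the density of $T$. Its proof is the argument for sources of high entropy from \cite{GW,RVW}.

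\begin{lemma}\label{lem:bal}
For every $\eta\in(0,1)$ there is $M=M(\eta)\ge1$ such that for all integers $\ell\ge1$ and $0\le\Delta\le\ell$ there is an explicit $(2^{\ell-\Delta},M,\eta)$-balancer on $\{0,1\}^\ell$ of length at most $2^{M\log^3(\Delta+2)}$.
\end{lemma}
{\bf Proof.} It suffices to achieve tolerance $4\eta$ when $1/\eta$ is a power of two. Let $a=a(\eta)$, let $\nu$ be the least integer with $0.9^\nu2^{\Delta/2}\le\eta$, and put $\kappa=3\nu+a$. Let $b$ be the least integer such that $b\ge\kappa+\Delta+\log(1/\eta)$ and $\ell-b$ is even. Then $b/(\Delta+1)$ is bounded in terms of $\eta$ alone. If $\ell\le b$, the lemma follows from (\ref{B0}).

Otherwise write $x=(x',x'')$ with $x'\in V=\{0,1\}^{\ell-b}$ and $x''\in\{0,1\}^b$. A word $z\in\{0,1\}^{3\nu}$ encodes a composition $\omega_z$ of $\nu$ of the permutations of $V$ from F3. Using F1 with parameters $\kappa,b$, put
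\[
v_y(x)=\omega_{\Ext_y(x'')}(x').
\]
Let $X=(X',X'')$ be uniform on a set $T$ with $|T|=K=2^{\ell-\Delta}$. The values of $X'$ with fewer than $2^\kappa$ continuations in $T$ have total probability at most $2^{\ell-b+\kappa}/K\le\eta$. Conditioning on each of the other values and using F1, we see that $(y,X',\Ext_y(X''))$ is within $2\eta$ of $(y,X',Z)$, where $Z$ is uniform and independent of $(y,X')$.

The distribution $p$ of $X'$ satisfies $\|p\|_2^2\le\|p\|_\infty\le2^\Delta/|V|$. By F3, the distribution $W^\nu p$ of $\omega_Z(X')$ is within $\sqrt{|V|}\,0.9^\nu\|p\|_2\le\eta$ of uniform. Thus $(y,v_y(X))$ is within $3\eta$ of uniform. By (\ref{excess}), deleting on average at most $3\eta K$ points of $T$ leaves at most $K'=K/|V|=2^{b-\Delta}$ points in each fiber of $v_y$.

Each $\omega_z$ is a permutation, so $x\mapsto x''$ is injective on every fiber of $v_y$. Let $(f_{y'})$ be the $(K',2^a,\eta)$-balancer (\ref{B0}) on $\{0,1\}^b$, and apply it to what remains of each fiber. On average over $y'$ this deletes at most $|V|\eta K'=\eta K$ further points. Hence the maps $x\mapsto(v_y(x),f_{y'}(x''))\in V\times[K']$ form a $(K,2^a,4\eta)$-balancer of length at most $2^{2a\log^3(2b)}$. \epr

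For small sets we need a shorter list, but a weaker property is enough.

\begin{lemma}\label{lem:small}
Let $a=a(1/4)$ and $c=2^{-a-2}$. For all integers $1\le\rho\le m$ there is an explicit list $\cG(m,\rho)$ of maps $g:\{0,1\}^m\to[2^\rho]$ such that $\bE_g|g(U)|\ge c2^\rho$ whenever $|U|=2^\rho$, and
\begin{equation}\label{Gsize}
\log|\cG(m,\rho)|\le\log(4m\rho)+a\log^3\big(2\rho\log(4m\rho)\big).
\end{equation}
\end{lemma}
{\bf Proof.} Let $q$ be the power of two in $[2m\rho,4m\rho)$, and view $\{0,1\}^m$ as a subset of $\mathbb F_q^m$. By F2, $\bE_y|\Gamma_y(U)|\ge2^\rho/2$. Identify $\mathbb F_q^\rho$ with $\{0,1\}^{\rho\log q}$, and let $(f_{y'})$ be the $(2^\rho,2^a,1/4)$-balancer (\ref{B0}) on this set. Take all compositions $g=f_{y'}\circ\Gamma_y$. Applying (\ref{image}) to the sets $\Gamma_y(U)$, we get $\bE_g|g(U)|\ge2^{-a}(2^\rho/2-2^\rho/4)=c2^\rho$. \epr

\subsection{Construction of the partitions}
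For $j=0$ there is nothing to prove. Fix $1\le j\le\ell$, put $t=2^j$ and $\lambda=\lambda_j$, and view $[n]$ as a subset of $\{0,1\}^\ell$.

$1^0$. It suffices to find at most $O(1)\lambda^{2+\delta}$ maps $\varphi:\{0,1\}^\ell\to[t]$ such that every $S$ with $|S|\ge C\lambda t$ satisfies $|\varphi(S)|\ge t/C$ for one of them. Indeed, partition $[n]$ into the fibers of $\varphi$, and cut each fiber into as few cells of cardinality at most $2^{\ell-j}$ as possible. This gives at most $t+n2^{j-\ell}\le2t$ cells, and $S\subset[n]$ meets at least $|\varphi(S)|$ of them.

$2^0$. Let $c$ be as in Lemma \ref{lem:small} and $M=M(c/2)$ as in Lemma \ref{lem:bal}. Let $m$ be the least positive integer such that
\[
m\ge\lambda+\rho,\qquad\mbox{where }\rho=\lceil M\log^3(m+2)\rceil .
\]
Then $m/\lambda$ is bounded by an absolute constant. For $1\le\rho'\le\rho$, (\ref{Gsize}) gives $\log|\cG(m,\rho')|\le\log m+O(1)(\log\log(m+2))^3$, so that
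\begin{equation}\label{Gsize2}
|\cG(m,\rho')|\le O(1)\lambda^{1+\delta}.
\end{equation}
In what follows, short strings are padded with zeros when necessary. If $j\le\rho$, then $\ell\le m$, and the list $\cG(m,j)$ does what is needed: every $S$ with $|S|\ge t$ has an image of cardinality at least $ct$.

$3^0$. Now let $j>\rho$. Put $r=2^\rho$, $\kappa=j-\rho$ and $K=2^\kappa$, so that $Kr=t$ and $\ell-\kappa\le m$. Lemma \ref{lem:bal} gives a $(K,M,c/2)$-balancer on $\{0,1\}^\ell$ whose length is a power of two not exceeding $r$. Repeating its maps equally often, we write it as $(f_z)_{z\in[r]}$. Let $x^p$ denote the first $p$ bits of $x$, and $\bar x$ its last $\ell-\kappa$ bits. For $\kappa\le p<\ell$ and $g\in\cG(m,\rho)$ define
\[
\varphi_{p,g}(x)=\big(g(\bar x),\,f_{g(\bar x)}(x^p)\big)\in[r]\times[K].
\]
By (\ref{Gsize2}), there are at most $m|\cG(m,\rho)|\le O(1)\lambda^{2+\delta}$ such maps.

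$4^0$. Let $|S|\ge(2m+1)t$. Call a binary word {\sl heavy} if at least $r$ elements of $S$ begin with it. We claim that for some $p$ with $\kappa\le p<\ell$ there are at least $K$ heavy words of length $p$.

Suppose not. Since $r\ge2$, no word of length $\ell$ is heavy, so each $x\in S$ has a shortest non-heavy prefix of length at least $\kappa$. This prefix is either one of the $K$ words of length $\kappa$, or one of the at most $2mK$ one-bit extensions of heavy words of lengths $\kappa,\dots,\ell-1$. Fewer than $r$ elements of $S$ begin with a given non-heavy word. Hence $|S|<(2m+1)Kr$, a contradiction.

$5^0$. Fix such a $p$ and a set $T$ of $K$ heavy words of length $p$. For $v\in T$, choose $r$ elements $x\in S$ beginning with $v$, and let $U_v$ be the set of their endings $\bar x$. Since $p\ge\kappa$, these elements share their first $\kappa$ bits, and so $|U_v|=r$. By Lemma \ref{lem:small} and averaging, some $g$ satisfies $\sum_{v\in T}|g(U_v)|\ge cKr$. For this $g$ put
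\[
W_z=\{v\in T:\ z\in g(U_v)\},\qquad\mbox{so that}\quad\sum_{z\in[r]}|W_z|\ge cKr .
\]
If $v\in W_z$, then $(z,f_z(v))\in\varphi_{p,g}(S)$. By (\ref{image}),
\[
|\varphi_{p,g}(S)|\ge\sum_{z\in[r]}|f_z(W_z)|\ge{1\over M}\sum_{z\in[r]}\big(|W_z|-|T\setminus T_z|\big)\ge{cKr-cKr/2\over M}={c\,t\over2M}.
\]
The requirement of $1^0$ therefore holds for any integer $C\ge8$ which is at least $2M/c$ and bounds $(2m+1)/\lambda$ for all $\lambda\ge2$. \epr

\end{document}
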